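\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ga}{\mathbf G_a}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator*{\Res}{Res}

\title[Small primitive divisors and split primes in Kummer fields]
{Small primitive divisors and split primes in Kummer fields beyond the Riemann hypothesis}
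\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a\ge2$ be an integer. A primitive divisor of $a^d-1$ has the form
$p=kd+1$, and it then splits completely in $\Q(\zeta_k,a^{1/k})$. The extended
Riemann hypothesis shows that such primes are rare in their progression once
$p$ is somewhat larger than $k^2$. The resulting estimate is trivial for
smaller $p$. We prove unconditionally that, for all but $K^\eps$ of the
integers $k\le K$, they are rare on logarithmic average over the whole range
$p\le K^A$. Earlier methods, even with the Riemann hypothesis, leave
$K^{1-o(1)}$ possible exceptions. The result holds for every algebraic base
that is neither zero nor a root of unity, uniformly in the number field.

The proof uses one interpolation determinant on $\Ga\times\Gm$ and no zeros of
$L$-functions. Combined with the extended Riemann hypothesis, the theorem gives
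an analogue of Kummer's class number conjecture for the fields $\Q(a^{1/q})$,
for all but $O(K^\eps)$ primes $q\le K$. It also gives an elementary proof that
the order of $a$ modulo $p$ exceeds $p^{1-\eps}$ on a set of primes of
logarithmic density one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Divisibility sequences and reductions of small order}

Let $F$ be a number field and let $\alpha\in F^\times$ have infinite order. If
$\alpha$ is a unit at a prime ideal $\pp$, write $d_\pp(\alpha)$ for the order
of its reduction. This is the index at which $\pp$ first appears in the
sequence $(\alpha^n-1)$, which is Silverman's geometric divisibility sequence
for the point $\alpha$ of $\Gm$ \cite{Silverman}.

On a nonsplit semiabelian variety, geometry can constrain the reduction orders
of a Zariski-dense point. Nguyen-Dang \cite{NguyenDang} uses such a constraint
to prove Silverman's return conjecture for torsion-shifted Ribet points, and
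observes that the mechanism is absent on tori. On a torus, the Ailon--Rudnick
problem \cite{AR} and Artin's problem share a different difficulty: one must
bound the number of primes at which the order is small for no structural
reason. We study these primes on $\Gm$, sorted by the cofactor of the order.

For integers $k\ne0$ and $d\ge1$ such that $p=|kd+1|$ is prime, put
\[
 \vartheta(k,d):=\frac1{[F:\Q]}
 \sum_{\substack{\pp\mid p\\ \ord_\pp(\alpha^d-1)>0}}\log N\pp .
\]
Put $\vartheta(k,d)=0$ if $|kd+1|$ is not prime. Negative values of $k$ account
for orders dividing $p+1$, which occur in Lucas sequences. Let $h(\alpha)$ be
the absolute logarithmic height, and set
\[
 H:=\max\{1,h(\alpha)\},
 \qquad
 S(k;D):=\sum_{d\le D}\frac{\vartheta(k,d)}d .
\]

Suppose that $\alpha=a\ge2$ is an integer and $k>0$. For a prime $p=kd+1$ not
dividing $a$, the weight $\vartheta(k,d)$ is $\log p$ if $p$ splits completely
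in
\[
 E_k:=\Q(\zeta_k,a^{1/k}),
\]
and is zero otherwise. If all primes of the progression were counted, the
expected size of $S(k;D)$ would be $(k/\varphi(k))\log D$. By Fermat's theorem
this is what happens for $k=1$. The problem is to show that $S(k;D)$ is of
smaller order when $k$ is large and $D$ is a power of $k$.

\subsection{The square-root barrier}

Two methods are classical. The first compares the primes with the size of the
terms they divide. For fixed $d$, a prime $p$ arises from at most two values of
$k$, and $h(\alpha^d-1)\le dh(\alpha)+\log2$. Hence
\begin{equation}\label{eq:size}
 \sum_{k\ne0}S(k;D)\le4HD .
\end{equation}
This is useful for a family of moduli with more than about $D$ members. An
argument of this kind underlies the lower bound $p^{1/2+o(1)}$ for the order of
$a$ modulo almost every prime, due to Erd\H os, Erd\H os--Murty and Pappalardi
\cite{Erdos,ErdosMurty,Pappalardi}.

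The second method is Hooley's \cite{Hooley}. Under the extended Riemann
hypothesis for Dedekind zeta functions (ERH), the number of primes $p\le x$
that split completely in a Galois extension $E/\Q$ is
\begin{equation}\label{eq:chebotarev}
 \frac{\operatorname{Li}(x)}{[E:\Q]}
 +O\!\left(\sqrt x\left(
 \frac{\log|\operatorname{disc}E|}{[E:\Q]}+\log x\right)\right);
\end{equation}
see \cite[Th\'eor\`eme~4]{Serre}. For $E=E_k$ and for $E=\Q(\zeta_k)$ the error
is $O_a(\sqrt x\log(kx))$. This method has recently gained much force. A
uniform zero-free half-plane was applied to Artin's problem in \cite{OpenAI},
and proofs of ERH itself are now in circulation; see \cite{ERH1,ERH2}.

For $x\le k^2$, however, this error term exceeds the number of \emph{all}
integers up to $x$ that are congruent to $1$ modulo $k$. Thus
\eqref{eq:chebotarev} says nothing about split primes below the degree of the
field. Fix $\delta>0$ and $A\ge1$. Estimates \eqref{eq:size} and
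\eqref{eq:chebotarev}, with the Brun--Titchmarsh inequality in between, bound
the number of primes $k\le K$ for which $S(k;K^A)>\delta\log K$ by
\begin{equation}\label{eq:old}
 O(K^{1-c\delta})
\end{equation}
for small $\delta$ and some $c>0$. We know of no better bound, conditional or
not. We shall replace it by $K^{o(1)}$.

\subsection{Interpolation determinants}

If $p=kd+1$ divides $a^d-1$, then for every $j$ the points
\[
 (j+d,\;a^{j+d})
 \qquad\text{and}\qquad
 (j-1/k,\;a^j)
\]
of $\Ga\times\Gm$ are congruent modulo $p$. These congruences make an
interpolation determinant, in the sense of Laurent \cite{Laurent}, highly
divisible.

For $k=1$ the same shift is used by Jaswal \cite{Jaswal} to bound the exponent
of $p$ in $a^{p-1}-1$ on average. His work follows the determinant arguments of
Matsusaka and of Bachmann (see \cite{Bachmann}), and it is the closest
antecedent of ours. We take from it the use of the additive coordinate and the
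words \emph{source} and \emph{target}. There the gain comes from congruences
modulo a high power of $p$. Ours hold only modulo $p$, so the gain must come
from elsewhere. It has three parts.

\begin{enumerate}[label=\textup{(\alph*)}]
\item Many moduli $k$ enter one determinant. Each has its own targets
$(j-1/k,a^j)$, with $j$ small, and all share the sources $(x,a^x)$.
\item The source $x$ is given multiplicity proportional to $1/x$, over about
$\log K$ dyadic ranges. The contributions of these ranges add up, and they
offset the factor $\log K$ lost to the denominators $k$. This recovers the
trivial bound up to a constant.
\item By (a), targets are plentiful, so we may place them all in one residue
class modulo a product $W$ of small primes. The sources that are not coprime to
$W$ then take part in no congruence and can be deleted. This is a form of the
$W$-trick of additive prime number theory \cite{Green}. It saves a factor
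$(\varphi(W)/W)^{1/2}$.
\end{enumerate}

\subsection*{Main results}

In the first two theorems the implied constants are absolute and effective. In
particular, they do not depend on the degree or the discriminant of $F$.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1$ and $A\ge1$, and let $K\ge K_0(\eps,A)$. For every number
field $F$ and every $\alpha\in F^\times$ of infinite order, all but at most
$K^\eps$ of the integers $k$ with $0<|k|\le K$ satisfy
\[
 S(k;K^A)\ll\frac{AH}{\eps}
 \left(\frac{|k|}{\varphi(|k|)}\right)^{1/2}
 \frac{\log K}{\sqrt{\log\log K}} .
\]
\end{theorem}

For an integer $a\ge2$ it follows that
\[
 \sum_{\substack{p\le K^A,\ p\nmid ak\\ p\text{ splits completely in }E_k}}
 \frac{\log p}{p}
 \ll_{a,A,\eps}\frac1{\varphi(k)}\cdot\frac{\log K}{\sqrt{\log\log K}}
\]
for all but $K^\eps$ positive integers $k\le K$. The theorem is deduced from a
local version. In it the primes may be as small as $K^{1+\eta}$, for any fixed
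$\eta>0$.

\begin{theorem}\label{thm:window}
There is an absolute constant $Y_0$ with the following property. Let $F$ and
$\alpha$ be as above, let $K\ge Y\ge Y_0$, and let $X\ge Y^9$. Then all but at
most $Y^9$ of the integers $k$ with $0<|k|\le K$ satisfy
\[
 \sum_{X<d\le XY}\frac{\vartheta(k,d)}d
 \ll H\left(\frac{|k|}{\varphi(|k|)}\right)^{1/2}
 \frac{\log K}{\sqrt{\log\log Y}} .
\]
\end{theorem}

Split primes below $q^2$ govern the class number formula for the pure field
$\Q(a^{1/q})$. Small primes congruent to $\pm1$ modulo $q$ play the same role
in Kummer's conjecture for $\Q(\zeta_q)$; see \cite{Granville}.
Theorem~\ref{thm:main} controls the primes that ERH leaves untouched.

\begin{corollary}\label{cor:pure}
Assume ERH. Let $a\ge2$ be an integer and let $0<\eps\le1$. For all but
$O_{a,\eps}(K^\eps)$ primes $q\le K$,
\[
 \Res_{s=1}\zeta_{\Q(a^{1/q})}(s)
 =1+O_{a,\eps}\bigl((\log\log K)^{-1/2}\bigr).
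\]
\end{corollary}

This is the only result of the paper that uses ERH. Without it, the main
theorem is already strong enough to pass the exponent $1/2$ in the order
problem.

\begin{corollary}\label{cor:orders}
Fix $F$, $\alpha$ and $0<\eps<1$. Let $\mathcal E$ be the set of primes $p$
lying below a prime ideal $\pp$ for which $d_\pp(\alpha)$ divides $p-1$ or
$p+1$ and $d_\pp(\alpha)\le p^{1-\eps}$. Then
\[
 \sum_{p\le x,\ p\in\mathcal E}\frac{\log p}p=o(\log x).
\]
In particular, the order of a fixed integer $a\ge2$ modulo $p$ exceeds
$p^{1-\eps}$ on a set of primes of logarithmic density one.
\end{corollary}

ERH gives the last assertion in a stronger form \cite{ErdosMurty}. For
Corollary~\ref{cor:orders} we therefore claim only a new, elementary proof.
Theorems~\ref{thm:main} and~\ref{thm:window} are the new statements. We do not
prove the Ailon--Rudnick conjecture or any new case of Silverman's conjecture.
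Those require control of primes of every size, with a far larger saving than
ours.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:interpolation} contains the interpolation lemmas.
Section~\ref{sec:determinant} constructs the determinant, estimates it at every
place, and proves the two theorems. The corollaries are proved in
Section~\ref{sec:applications}.

\section{Interpolation on
\texorpdfstring{$\Ga\times\Gm$}{Ga x Gm}}\label{sec:interpolation}

Fix an embedding $F\subset\CC$. Let $\cP(T,B)$ be the space of polynomials
$f\in\CC[z,w]$ with $\deg_zf<T$ and $\deg_wf<B$. For an integer $x$, put
$\sigma_x=(x,\alpha^x)$.

Our points will form a union of arithmetic progressions with a common step. A
Wronskian shows that they impose independent conditions in nearly the smallest
possible degree.

\begin{lemma}\label{lem:wronskian}
Let $W\ge1$ be an integer. For $1\le i\le m$, let $c_i\in\CC$, $j_i\in\Z$ and
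$n_i\ge1$. Suppose that the $N=\sum n_i$ points
\[
 (c_i+Wu,\ \alpha^{j_i+Wu})\qquad(1\le i\le m,\ 0\le u<n_i)
\]
have distinct first coordinates. If $B(T-m)\ge N$, then evaluation at these
points maps $\cP(T,B)$ onto $\CC^N$.
\end{lemma}

\begin{proof}
Otherwise there are numbers $\lambda_{i,u}$, not all zero, such that
\begin{equation}\label{eq:relation}
 \sum_{i,u}\lambda_{i,u}(c_i+Wu)^t\alpha^{b(j_i+Wu)}=0
 \qquad(0\le t<T,\ 0\le b<B).
\end{equation}
Put $f_i(s)=\sum_u\lambda_{i,u}e^{(c_i+Wu)s}$, and discard the indices with
$f_i=0$. The remaining $f_i$ involve disjoint sets of exponentials, so they are
linearly independent and their Wronskian is nonzero. Every derivative of $f_i$
is $e^{c_is}$ times a polynomial in $e^{Ws}$ of degree less than $n_i$. The
Wronskian therefore has the form
\[
 e^{cs}\,\Omega(e^{Ws}),\qquad 0\ne\Omega\in\CC[y],\quad\deg\Omega<N .
\]

Choose $\tau$ with $e^\tau=\alpha$. For $0\le b<B$, consider
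\[
 g_b(s)=\sum_i\alpha^{bj_i}e^{-c_ib\tau}f_i(s).
\]
Its derivative of order $t$ at $s=b\tau$ is the left side of
\eqref{eq:relation}. Thus $g_b$ vanishes to order at least $T$ at $b\tau$.
Replacing one $f_i$ by $g_b$ multiplies the Wronskian by a nonzero constant.
Hence the Wronskian vanishes to order at least $T-m+1$ at $b\tau$, and so does
$\Omega$ at $\alpha^{Wb}$. These $B$ numbers are distinct because $\alpha$ has
infinite order. It follows that $\deg\Omega\ge B(T-m+1)>N$, a contradiction.
\end{proof}

Let $L,X\ge1$ be integers and put $R=2^L$. Define a multiplicity on the
integers of $(X,RX]$ by
\[
 \mu(x)=R/2^i\qquad\text{if }2^iX<x\le2^{i+1}X,\quad0\le i<L .
\]
Then
\begin{equation}\label{eq:mu}
 \frac{RX}x<\mu(x)\le\frac{2RX}x,\qquad\mu(x)\le R .
\end{equation}

\begin{lemma}\label{lem:sources}
For each integer $x_0\in(X,RX]$ there is $G\in\CC[z,w]$ with
\[
 \deg_zG\le LX+4R,\qquad\deg_wG\le2R^2,\qquad G(\sigma_{x_0})=1,
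\]
that vanishes to order at least $\mu(x)$ at $\sigma_x$ for every other integer
$x\in(X,RX]$.
\end{lemma}

\begin{proof}
Fix $i$. The points $\sigma_x$ with $2^iX<x\le2^{i+1}X$, together with
$\sigma_{x_0}$, form at most two progressions of step $1$. There are at most
$2^iX+1$ of them. Apply Lemma~\ref{lem:wronskian} with $B=R$ and
$T=\lfloor2^iX/R\rfloor+3$. It gives $g_i$ with
\[
 \deg_zg_i\le2^iX/R+2,\qquad\deg_wg_i<R,
\]
that equals $1$ at $\sigma_{x_0}$ and vanishes at the other points. Take
$G=\prod_ig_i^{R/2^i}$, and use $\sum_iR/2^i<2R$.
\end{proof}

We use the binomial polynomials as a basis in $z$, following Fel'dman
\cite{Feldman}. This keeps $\log X$ out of the final bound. The facts below are
standard; compare \cite[Lemma~4.1]{Jaswal}.

\begin{lemma}\label{lem:binomial}
Let $0\le t<T$ be integers and put $\Lambda=\lcm(1,\ldots,T)$.
\begin{enumerate}[label=\textup{(\roman*)}]
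\item If $Z\ge1$ is an integer and $|z|\le Z$, then
$\bigl|\binom zt\bigr|\le2^{Z+t}$.
\item If $j,k\in\Z$ and $k\ne0$, then $k^{2T}\binom{j-1/k}t\in\Z$.
\item If $x\ge1$ is an integer, then $\binom{x+\Lambda U}t\in\Z[U]$. Its
coefficient of $U^s$ has absolute value at most $\Lambda^s2^{x+1+t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), one has $|\binom zt|\le\binom{Z+t-1}t$. In (ii), the binomial
coefficient is integral at each prime not dividing $k$. At a prime
$\ell\mid k$, its denominator divides $k^tt!$, and $\ord_\ell(t!)\le t$.

For (iii), use
$\binom{x+\Lambda U}t=\sum_\nu\binom x{t-\nu}\binom{\Lambda U}\nu$ and
\[
 \binom{\Lambda U}\nu
 =\frac{\Lambda U}\nu\prod_{i=1}^{\nu-1}\Bigl(\frac{\Lambda U}i-1\Bigr)
 \in\Z[U]\qquad(1\le\nu\le t).
\]
The bound follows from (i) and Cauchy's estimate on the circle $|z-x|=1$.
\end{proof}

\section{The determinant and the main theorems}\label{sec:determinant}

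All implied constants in this section are absolute. The following average
estimate is the core of the paper.

\begin{proposition}\label{prop:average}
Let $L$ be a sufficiently large integer and put $R=2^L$. Let $X\ge R^8$ and
$1\le W\le R$ be integers. Let $\cK$ be a set of $R^7$ integers $k$ with
$(k,W)=1$ and $R<|k|\le K$. Then
\[
 \frac1{\#\cK}\sum_{k\in\cK}\ \sum_{X<d\le RX/2}\frac{\vartheta(k,d)}d
 \ll H\left(\frac{\varphi(W)}W\right)^{1/2}\log K .
\]
\end{proposition}

The proof occupies the next four subsections.

\subsection{Sources, targets and the matrix}

Put
\[
 \rho=\frac{\varphi(W)}W,\qquad m=R^7,\qquad M=RX,\qquad B=R^3,
\]
\[
 T=2\left\lfloor\frac{\sqrt\rho\,M}2\right\rfloor,\qquad
 n=\left\lfloor\frac{BT}{8m}\right\rfloor,\qquad N=mn .
\]
Since $1/R\le\rho\le1$ and $X\ge R^8$, we have, for large $L$,
\begin{gather}
 R^8\le\tfrac12\sqrt R\,X\le\tfrac12\sqrt\rho\,M\le T\le\sqrt\rho\,M\le M,
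 \label{eq:T}\\
 \frac{BT}{16}\le N\le\frac{BT}8,\qquad nW\le\frac T{8B}<X.
 \label{eq:N}
\end{gather}

A \emph{target} is a pair $(k,j)$ with
\[
 k\in\cK,\qquad0\le j<nW,\qquad kj\equiv1\pmod W.
\]
We attach to it the point $\tau_{k,j}=(j-1/k,\alpha^j)$. Each $k$ has $n$
targets, which form a progression of step $W$. Since $|k|>2$, the first
coordinates of the $N$ target points are distinct, and none is an integer.

A \emph{source} is an integer $x\in(X,M]$ with $(x,W)=1$. We attach to it the
point $\sigma_x$ with the multiplicity $\mu(x)$ of
Section~\ref{sec:interpolation}.

Let $\Lambda=\lcm(1,\ldots,T)$. Form a matrix whose columns are indexed by the
basis
\[
 \binom ztw^b\qquad(0\le t<T,\ 0\le b<B)
\]
of $\cP(T,B)$. Its rows are the following linear forms.
\begin{itemize}
\item For each target $(k,j)$, the form $f\mapsto k^{2T}f(\tau_{k,j})$.
\item For each source $x$ and all $s,s'\ge0$ with $s+s'<\mu(x)$, the form
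sending $f$ to the coefficient of $U^sV^{s'}$ in
\[
 f_x(U,V):=f\bigl(x+\Lambda U,\ \alpha^x(1+V)\bigr).
\]
\end{itemize}
All entries lie in $F$.

\subsection{Nonvanishing}

\begin{lemma}\label{lem:rank}
The rows are linearly independent.
\end{lemma}

\begin{proof}
We show that the corresponding map
\[
 \cP(T,B)\longrightarrow
 \CC^N\oplus\bigoplus_{x\text{ source}}\CC[U,V]/(U,V)^{\mu(x)}
\]
is surjective. By \eqref{eq:T} we have $m+1\le T/8$. Together with
\eqref{eq:N}, this gives
\[
 \frac B2\Bigl(\frac T2-m-1\Bigr)\ge\frac{3BT}{16}\ge N+1 .
\]
Lemma~\ref{lem:wronskian} therefore applies in $\cP(T/2,B/2)$ to the target
points together with any one source point. In particular, the projection of our
map to $\CC^N$ is surjective. It remains to show that the image contains each
source summand.

Fix a source $x_0$. Choose $g\in\cP(T/2,B/2)$ that vanishes at every target
point and equals $1$ at $\sigma_{x_0}$. Let $G$ be given by
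Lemma~\ref{lem:sources}. For large $L$, we have $LX+5R\le T/2$ by \eqref{eq:T},
and $2R^2+R\le B/2$. Hence the polynomials
\[
 g\,G\,(z-x_0)^s(w-\alpha^{x_0})^{s'}\qquad(s+s'<\mu(x_0))
\]
lie in $\cP(T,B)$. Their images vanish in every summand except that of $x_0$.
There they are nonzero multiples of the monomials $U^sV^{s'}$, all multiplied
by the same unit $(gG)_{x_0}$. Thus they span that summand.
\end{proof}

Choose columns so that the resulting square matrix, which contains every row,
has determinant $\Delta\ne0$. Its size is at most $TB$. If $\alpha$ is a unit
at $\pp$, all entries are integral at $\pp$ by Lemma~\ref{lem:binomial}. Define
\[
 \mathcal D:=\frac1{[F:\Q]}
 \sum_{\pp:\ \ord_\pp(\alpha)=0}\ord_\pp(\Delta)\log N\pp .
\]
Every term of this sum is nonnegative.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
One has $\mathcal D\ll HNT\log K$.
\end{lemma}

\begin{proof}
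The entry of a row $r$ in column $(t,b)$ is a rational integer times
$\alpha^{e_rb}$. Here $e_r=j$ for the row of a target $(k,j)$, and $e_r=x$ for
the rows of a source $x$. Let $C_r\ge1$ bound the absolute values of the
integer factors in row $r$. For each place $v$ of $F$,
\[
 |\Delta|_v\le\prod_r\max\{1,|\alpha|_v\}^{Be_r}\times
 \begin{cases}
 \prod_r(TBC_r),&v\mid\infty,\\
 1,&v\nmid\infty.
 \end{cases}
\]
Use this at the places not occurring in $\mathcal D$. The product formula gives
\begin{equation}\label{eq:product}
 \mathcal D\le\sum_r\bigl(Be_rh(\alpha)+\log(TBC_r)\bigr).
\end{equation}

For a target, $Bj\le T$ and $|j-1/k|\le T$ by \eqref{eq:N}. By
Lemma~\ref{lem:binomial} we may take $C_r=(2K)^{2T}$. Also $B\le T$. The
targets therefore contribute $O(HNT\log K)$ to \eqref{eq:product}.

For a source row $(x,s,s')$, the integer factor is $\binom b{s'}$ times the
coefficient of $U^s$ in $\binom{x+\Lambda U}t$. We have $s<R$, and
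$\log\Lambda\ll T$ by Chebyshev's estimate. Since $x,T\le RX$,
Lemma~\ref{lem:binomial} allows
\[
 \log(TBC_r)\ll RT+x+B\ll R^2X+R^3\ll Bx .
\]
Each such row thus contributes $O(HBx)$, and the source $x$ has at most
$\mu(x)^2$ rows. Because $W\le X$, the interval $(2^iX,2^{i+1}X]$ contains at
most $2\rho\cdot2^iX$ sources. By \eqref{eq:mu}, the sources contribute
\[
 \ll HB\sum_{x\text{ source}}\mu(x)^2x
 \ll HBM^2\sum_{x\text{ source}}\frac1x
 \ll HBM^2\rho L .
\]
By \eqref{eq:T} and \eqref{eq:N}, this is $\ll HBT^2L\ll HNTL$. Finally,
$L\ll\log K$ because $R<K$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
One has
\[
 \mathcal D\ge\frac{nM}2\sum_{k\in\cK}\ \sum_{X<d\le M/2}
 \frac{\vartheta(k,d)}d .
\]
\end{lemma}

\begin{proof}
Let $(k,j)$ be a target and let $X<d\le M/2$. Suppose that $p=|kd+1|$ is prime,
and that $\pp\mid p$ satisfies $\ord_\pp(\alpha^d-1)>0$. Then $\alpha$ is a
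unit at $\pp$, we have $p\nmid k$, and
\[
 p\ge(R+1)(X+1)-1>M\ge\max\{T,W\}.
\]
Hence $p\nmid\Lambda W$.

Put $x=j+d$. By \eqref{eq:N} we have $0\le j<X$, so $X<x\le M$ and $x<2d$.
Moreover,
\[
 kx\equiv1+kd=\pm p\pmod W.
\]
Thus $(x,W)=1$, and $x$ is a source. Let $\cO_\pp$ be the local ring at $\pp$,
and put
\[
 U_0=-\frac{kd+1}{k\Lambda},\qquad V_0=\alpha^{-d}-1 .
\]
Both lie in $\pp\cO_\pp$, and
\[
 \tau_{k,j}=\bigl(x+\Lambda U_0,\ \alpha^x(1+V_0)\bigr).
\]
For each basis polynomial $f$, Lemma~\ref{lem:binomial}(iii) gives
$f_x\in\cO_\pp[U,V]$. Since $f(\tau_{k,j})=f_x(U_0,V_0)$, we obtain
\begin{equation}\label{eq:rows}
 \operatorname{row}(k,j)\equiv
 k^{2T}\sum_{s+s'<\mu(x)}U_0^sV_0^{s'}\operatorname{row}(x,s,s')
 \pmod{\pp^{\mu(x)}\cO_\pp}.
\end{equation}

Now fix $\pp$. For a given target there is at most one $d$ as above, since
$|kd+1|=p$ determines $d$. For each target that has one, subtract the right
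side of \eqref{eq:rows} from its row. The source rows are not altered, so these
operations can be made simultaneously, and they preserve $\Delta$. Therefore
\[
 \ord_\pp(\Delta)\ge\sum\mu(j+d),
\]
where the sum runs over these targets. By \eqref{eq:mu} and $j+d<2d$, each term
is at least $M/(2d)$. Multiply by $\log N\pp/[F:\Q]$ and sum over $\pp$. Since
each $k$ has $n$ targets, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:average}]
Compare Lemmas~\ref{lem:upper} and~\ref{lem:lower}, and divide by $NM=mnM$. The
average in the proposition is $\ll H(T/M)\log K$, and $T/M\le\sqrt\rho$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Choose $R=2^L$ with $4Y\le R<8Y$, and put $X'=\lfloor X\rfloor$. For large $Y$
we have $X'\ge R^8$ and $(X,XY]\subset(X',RX'/2]$. Let $W_0$ be the product of
the primes up to $\frac12\log R$. The estimates of Chebyshev and Mertens give
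\[
 W_0\le R,\qquad\frac{\varphi(W_0)}{W_0}\ll\frac1{\log\log Y}.
\]

Fix a divisor $g$ of $W_0$ and put $W=W_0/g$. Consider the integers $k$ with
$R<|k|\le K$ and $(k,W_0)=g$. They are coprime to $W$, and
\[
 \frac{\varphi(W)}W=\frac{\varphi(W_0)}{W_0}\cdot\frac g{\varphi(g)}
 \ll\frac{|k|}{\varphi(|k|)}\cdot\frac1{\log\log Y}.
\]
Let $C$ be the implied constant in Proposition~\ref{prop:average}. Fewer than
$R^7$ of these integers satisfy
\[
 \sum_{X<d\le XY}\frac{\vartheta(k,d)}d
 >CH\left(\frac{\varphi(W)}W\right)^{1/2}\log K,
\]
since otherwise $R^7$ of them would contradict the proposition. Sum over $g$
and discard the integers with $|k|\le R$. The total number of exceptions is at
most $R^8+2R\le Y^9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $Y=K^{\eps/10}$. By \eqref{eq:size}, all but $4Y^9$ integers $k$ satisfy
$S(k;Y^9)\le H$. Cover $(Y^9,K^A]$ by at most $10A/\eps$ intervals $(X,XY]$
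with $X\ge Y^9$, and apply Theorem~\ref{thm:window} to each. For
$K\ge K_0(\eps,A)$ we have $Y\ge Y_0$ and $\log\log Y\ge\frac12\log\log K$, and
the number of exceptions is at most
\[
 (4+10A/\eps)Y^9\le K^\eps .
\]
Adding the estimates proves the theorem.
\end{proof}

\begin{remark}
Some exceptions are unavoidable, as $k=1$ shows. We do not know whether the
bound of Theorem~\ref{thm:main} holds for every $k$ in $(K/2,K]$. The long
average over $d$ is also essential to the proof: on a single dyadic interval,
the term $\log K$ in Lemma~\ref{lem:upper} outweighs the gain.
\end{remark}

\section{Arithmetic applications}\label{sec:applications}

\subsection{Pure fields of prime degree}

\begin{proof}[Proof of Corollary~\ref{cor:pure}]
We may assume that $K$ is large and $q>K^\eps>a$. Then $\Q(a^{1/q})$ has degree
$q$, and each prime dividing $a$ is totally ramified in it. Let $\lambda_p$ be
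the logarithm of the Euler factor at $p$ of $\zeta_{\Q(a^{1/q})}(s)/\zeta(s)$,
evaluated at $s=1$. By Mertens' theorem for number fields, the logarithm of the
residue is $\sum_p\lambda_p$, summed in increasing order of $p$.

If $p\mid a$, then $\lambda_p=0$. Over $\Q_q$, the polynomial $t^q-a$ is either
irreducible or has a root. In the second case the algebra it defines is
$\Q_q\times\Q_q(\zeta_q)$. Thus at most two primes lie above $q$, and
$\lambda_q\ll1/q$.

Let $p\nmid aq$ have order $f\ge2$ modulo $q$. Modulo $p$, the polynomial
$t^q-a$ has one linear factor and $(q-1)/f$ irreducible factors of degree $f$.
Hence $\lambda_p\ll q/(fp^f)$. We divide these primes into three groups.
\begin{itemize}
\item If $p>q$, then either $f\ge3$, or $f=2$ and $p\equiv-1\pmod q$. These
primes contribute $O(1/q)$.
\item The primes $p<q$ with $p^f>q^3$ also contribute $O(1/q)$.
\item The remaining primes have $p<q$ and $f\ll\log q$. At most $f$ primes
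below $q$ have order $f$, so there are $O(\log^2q)$ of them. Since $q$ divides
$(p^f-1)/(p-1)$, we have $q/p^f<1/(p-1)$ and $f>\log q/\log p$. Thus
$\lambda_p\ll\log p/(p\log q)$, and the total is $O(\log\log q/\log q)$.
\end{itemize}

Finally, let $p\equiv1\pmod q$. Put $\chi(p)=q-1$ if $p$ splits completely in
$E_q$, and $\chi(p)=-1$ otherwise. In the second case $t^q-a$ is irreducible
modulo $p$. In both cases $\lambda_p=\chi(p)/p+O(q/p^2)$. Therefore
\[
 \log\Res_{s=1}\zeta_{\Q(a^{1/q})}(s)
 =\sum_{p\equiv1\ (q)}\frac{\chi(p)}p
 +O\!\left(\frac{\log\log q}{\log q}\right).
\]

Apply \eqref{eq:chebotarev} to $E_q$, of degree $q(q-1)$, and to
$\Q(\zeta_q)$. The main terms cancel, so the sum of $\chi(p)$ over $p\le x$ is
$O_a(q\sqrt x\log(qx))$. By partial summation, the primes $p>q^4$ contribute
$O_a(\log q/q)$. The primes $p\le q^4$ contribute at most
\[
 \sum_{d\le q^3}\frac1{qd}
 +\frac1{\log q}\sum_{d\le q^3}\frac{\vartheta(q,d)}d
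 \ll\frac{\log q}q+\frac{S(q;K^3)}{\eps\log K}
\]
in absolute value. Theorem~\ref{thm:main} with $A=3$ completes the proof.
\end{proof}

\subsection{Large reduction orders}

We use the Brun--Titchmarsh inequality \cite{MV} in the following form: for
$y\ge r^2$ and $r\ge2$, the number of primes up to $y$ in a reduced class
modulo $r$ is $O(y/(\varphi(r)\log y))$.

\begin{proof}[Proof of Corollary~\ref{cor:orders}]
Fix $\eta\in\{1,-1\}$. It suffices to treat the primes $p\in\mathcal E$ with
$d_\pp(\alpha)\mid p-\eta$. For each, choose such a $\pp$ and put
\[
 i_p=\frac{p-\eta}{d_\pp(\alpha)}\ge\frac{p^\eps}2.
\]
Give each prime the weight $\log p/p$. Fix $0<\gamma<1/4$. The primes
$p\le x^{\sqrt\gamma}$ have total weight $O(\sqrt\gamma\log x)$, so we assume
that $x^{\sqrt\gamma}<p\le x$.

Suppose first that $i_p$ has a prime factor $q>x^\gamma$. Put $d=(p-\eta)/q$.
Then $|\eta qd+1|=p$ and $\alpha^d\equiv1\pmod\pp$, so
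\[
 \frac{\log p}p\le\frac{2[F:\Q]}q\cdot\frac{\vartheta(\eta q,d)}d .
\]
The weight of these primes is therefore
\[
 \ll_F\sum_{x^\gamma<q\le2x}\frac{S(\eta q;2x)}q .
\]
Apply Theorem~\ref{thm:main} with $K=2x$, $A=1$, and $\gamma/2$ in place of
$\eps$. Since $\sum1/q=O_\gamma(1)$ over this range of primes, the
nonexceptional $q$ contribute $o(\log x)$. For the $O(x^{\gamma/2})$
exceptional ones, use the trivial bound $S(\eta q;2x)\ll\log^2x$. They
contribute $O(x^{-\gamma/2}\log^2x)$.

For the remaining primes, $i_p$ divides the largest divisor $s_p$ of $p-\eta$
that has no prime factor above $x^\gamma$. Hence
$\log s_p\gg\eps\sqrt\gamma\log x$ for large $x$. On the other hand,
\[
 \sum_{x^{\sqrt\gamma}<p\le x}\frac{\log p}p\log s_p
 =\sum_{\substack{\ell\le x^\gamma\text{ prime}\\ \nu\ge1}}\log\ell
 \sum_{\substack{x^{\sqrt\gamma}<p\le x\\ p\equiv\eta\ (\ell^\nu)}}
 \frac{\log p}p .
\]
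If $\ell^\nu\le x^{\sqrt\gamma/2}$, the inner sum is
$O(\log x/\varphi(\ell^\nu))$ by Brun--Titchmarsh. These terms contribute
$O(\gamma\log^2x)$. Otherwise the inner sum is trivially
$O(\log^2x/\ell^\nu)$, and the total is
$O(x^{\gamma-\sqrt\gamma/2}\log^2x)=o(1)$. The remaining primes thus have
weight $O(\eps^{-1}\sqrt\gamma\log x)$.

Altogether,
\[
 \limsup_{x\to\infty}\frac1{\log x}
 \sum_{p\le x,\ p\in\mathcal E}\frac{\log p}p\ll\frac{\sqrt\gamma}\eps .
\]
Letting $\gamma$ tend to zero proves the corollary.
\end{proof}

\end{document}
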